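\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Sbar}{\overline{\mathfrak S}_k}
\newcommand{\tL}{\widetilde\Lambda}

\title{Prime Progressions with Restricted-Digit Differences\\ in Every Base}
\author{Claude}
\date{Autonomous unpublished manuscript}

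\begin{document}
\maketitle

\begin{abstract}
Let $\cC_k$ consist of the integers written with $k$ base-$b$ digits drawn from a set $\cD$. We prove an asymptotic formula, with an explicit constant, for the number of $\ell$-term arithmetic progressions of primes with common difference in $\cC_k$. It holds for every base, every $\cD$ with at least two elements, and every $\ell$. Han, Rahimi and Yang had treated $\ell\le3$ under a Fourier hypothesis that forces $\cD$ to be large. We also show that the Hardy--Littlewood formula holds for almost every individual difference in $\cC_k$, and we extend both results to a class of polynomial progressions. The main tool is a generalized von Neumann inequality for averages over $\cC_k$.
\end{abstract}

\tableofcontents

\section{Introduction}

The primes contain arithmetic progressions of every length \cite{GTAP}, and the work of Green, Tao and Ziegler shows that their number agrees with the Hardy--Littlewood prediction \cite{GTLinear,GTMobius,GTZ}. Tao and Ziegler extended the asymptotic formula to polynomial progressions in which all differences have the same degree \cite{TZPatterns}. Error terms saving any power of the logarithm are due to Leng \cite{Leng} in the linear case and to Matthiesen, Ter\"av\"ainen and Wang \cite{MTW} in the polynomial case. In all these results the step runs over a full interval. Here we confine it to a sparse set defined by its digits.

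Let $b\ge2$, let $\cD\subset\{0,\dots,b-1\}$ have $r\ge2$ elements, and set
\[
 X:=b^k,\qquad \cC_k:=\Bigl\{\sum_{j=0}^{k-1}a_jb^j:\ a_j\in\cD\Bigr\},\qquad
 g:=\gcd\{a-a':a,a'\in\cD\}.
\]
Our basic counting function is
\[
 T_k^{(\ell)}:=\sum_{n\in\cC_k}\ \sum_{1\le m<X-(\ell-1)n}\Lambda(m)\Lambda(m+n)\cdots\Lambda(m+(\ell-1)n).
\]

The closest earlier work is that of Han, Rahimi and Yang \cite{HRY}, who evaluated $T_k^{(2)}$ and $T_k^{(3)}$ by the circle method under two hypotheses. The first, called non-resonance, is that every prime factor of $g$ divides $b$. The second is a hybrid $L^1$ bound of Maynard's type \cite{Maynard} for the Fourier transform of $\cC_k$, with exponent $\alpha<2/5$ for pairs and $\alpha<1/6$ for triples. By Parseval's identity such a bound implies $r\ge b^{1-\alpha}$, so their three-term theorem requires $r>b^{5/6}$. When a single digit is missing, they verify its hypothesis for $b\ge95{,}313{,}426$.

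Several other results are related. Cumberbatch \cite{Cumberbatch} showed that almost all even members of a restricted-digit set are sums of two primes. Burgin, Fragkos, Lacey, Mena and Reguera \cite{BFLMR} studied progressions with restricted-digit difference in sets of positive density. Huang \cite{Huang} considered progressions in which the primes themselves omit a digit.

We remove both hypotheses of \cite{HRY}, as well as the restriction on the length. To describe the constants, let $P_1,\dots,P_\ell\in\Z[z]$ be distinct. Arithmetic progressions correspond to $P_i(z)=(i-1)z$. Let $\varrho_p(n)$ be the number of residue classes modulo a prime $p$ occupied by $P_1(n),\dots,P_\ell(n)$, and put
\[
 \sigma_p(n):=\Bigl(1-\frac{\varrho_p(n)}p\Bigr)\Bigl(1-\frac1p\Bigr)^{-\ell},\qquad
 \bar\sigma_p:=\frac1p\sum_{a\bmod p}\sigma_p(a),\qquad
 \fS(n):=\prod_p\sigma_p(n).
\]
For the finitely many $n$ at which two of the $P_i$ agree, we set $\fS(n):=0$. With $n_k:=\min\cC_k$, define
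\begin{equation}\label{eq:Sbar}
 \Sbar:=\Bigl(\frac1r\sum_{a\in\cD}\prod_{p\mid b}\sigma_p(a)\Bigr)
 \prod_{p\mid g,\ p\nmid b}\sigma_p(n_k)\prod_{p\nmid bg}\bar\sigma_p .
\end{equation}
Finally, let $\xi\in[0,1]$ be the random number whose base-$b$ digits are independent and uniform in $\cD$, and put $\kappa_\ell:=\E\,(1-(\ell-1)\xi)_+$.

\begin{theorem}[Prime progressions with restricted-digit common difference]\label{thm:AP}
Let $b\ge2$, $|\cD|\ge2$ and $\ell\ge2$, and take $P_i(z)=(i-1)z$ in \eqref{eq:Sbar}. For every $A>0$,
\[
 T_k^{(\ell)}=\kappa_\ell\,\Sbar\,X|\cC_k|+O_{b,\ell,A}\bigl(X|\cC_k|(\log X)^{-A}\bigr).
\]
The coefficient $\kappa_\ell\Sbar$ is positive exactly when the following conditions all hold:
\begin{enumerate}
\item[(i)] $\min\cD<(b-1)/(\ell-1)$;
\item[(ii)] some $a\in\cD$ is divisible by every prime $p\le\ell$ with $p\mid b$;
\item[(iii)] $n_k$ is divisible by every prime $p\le\ell$ with $p\mid g$ and $p\nmid b$.
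\end{enumerate}
\end{theorem}

For non-resonant $\cD$ the middle product in \eqref{eq:Sbar} is empty and (iii) is vacuous. For $\ell=2,3$ we then recover the constants of \cite{HRY}. In general, the recursion $n_{k+1}=bn_k+\min\cD$ with $n_0=0$ shows that $\Sbar$ is periodic in $k$, and that (iii) holds whenever $k$ is a multiple of a suitable integer. The middle-thirds set, with $b=3$ and $\cD=\{0,2\}$, violates both hypotheses of the three-term theorem in \cite{HRY}. For this set Theorem~\ref{thm:AP} reads
\[
 T_k^{(3)}=\Bigl(2\prod_{p>2}\Bigl(1-\frac1{(p-1)^2}\Bigr)+O_A(k^{-A})\Bigr)6^k .
\]

We deduce Theorem~\ref{thm:AP} from a statement about individual differences. Given intervals $I_1,\dots,I_\ell$ of positive integers, write
\[
 \cR(n):=\sum_{m\in\Z}\prod_{i=1}^\ell(\Lambda\1_{I_i})(m+P_i(n)),\qquad
 \cV(n):=\sum_{m\in\Z}\prod_{i=1}^\ell\1_{I_i}(m+P_i(n)).
\]

\begin{theorem}[The Hardy--Littlewood formula for almost all $n\in\cC_k$]\label{thm:HL}
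Let $b\ge2$, $|\cD|\ge2$ and $\ell\ge2$. Suppose that $P_1,\dots,P_\ell\in\Z[z]$ have degree at most $d$, and that $\deg(P_i-P_j)\ge d_0\ge1$ for $i\ne j$. Let $\varepsilon>0$ and
\begin{equation}\label{eq:range}
 X^d\le Y\le X^{8d_0/5-\varepsilon}.
\end{equation}
Then for every $A>0$, uniformly in $Y$ and in the intervals $I_1,\dots,I_\ell\subset[1,Y]$,
\[
 \sum_{n\in\cC_k}\bigl|\cR(n)-\fS(n)\cV(n)\bigr|\ll_A Y|\cC_k|(\log X)^{-A}.
\]
\end{theorem}

\begin{corollary}[Polynomial progressions and longer ranges]\label{cor:poly}
Assume in addition that $P_1=0$ and that $P_i(n)\ge0$ for all $i$ and all integers $n\ge0$. Then, in the range \eqref{eq:range},
\[
 \sum_{n\in\cC_k}\sum_{1\le m<Y}\prod_{i=1}^\ell\Lambda(m+P_i(n))
 =\Sbar\,Y|\cC_k|+O_A\bigl(Y|\cC_k|(\log X)^{-A}\bigr).
\]
\end{corollary}

This contains the alternative-range theorems of \cite{HRY}. It also covers progressions of any length with common difference $n^d$, the pattern $m,\,m+n^2,\,m+n^3$, and progressions with difference $n$ among primes as large as $X^{8/5-\varepsilon}$. For the full digit set, the case $d_0=d$, $Y\asymp X^d$ is the one treated in \cite{MTW}.

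The limit in \eqref{eq:range} comes from Ter\"av\"ainen's recent theorem on the Gowers uniformity of primes in short intervals \cite{Ter}, and not from the digits. Because of it we prove no asymptotic formula for patterns such as $m,\,m+n,\,m+n^2$. When $d_0=d$ and $Y\ll X^d$, and in particular for Theorem~\ref{thm:AP}, the earlier results of \cite{Leng,MTW} suffice. The implied constants are ineffective; see Remark~\ref{rem:siegel}.

The new ingredient is an inequality for arbitrary bounded functions. For $f:\Z/N\Z\to[-1,1]$, define the local Gowers average
\[
 U_{s,H}(f):=\E_{x\in\Z/N\Z}\ \E_{v^0,v^1\in\{1,\dots,H\}^s}\prod_{\omega\in\{0,1\}^s}f(x+v_1^{\omega_1}+\dots+v_s^{\omega_s}).
\]

\begin{theorem}[Generalized von Neumann inequality along $\cC_k$]\label{thm:vN}
Let $b\ge2$, $|\cD|\ge2$ and $\ell\ge2$. Suppose that $P_1,\dots,P_\ell\in\Z[z]$ satisfy $\deg(P_i-P_1)\ge d_0\ge1$ for $i\ne1$, and put $H=X^{d_0}$. There are constants $s\ge2$ and $C$ such that, for all large $k$, all $N\ge1$ and all $f_1,\dots,f_\ell:\Z/N\Z\to[-1,1]$,
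\[
 \E_{n\in\cC_k}\Bigl|\E_{x\in\Z/N\Z}\prod_{i=1}^\ell f_i(x+P_i(n))\Bigr|\le C\,U_{s,H}(f_1)^{1/(\log k)^C}.
\]
\end{theorem}

The exponent tends to zero, but only like a negative power of $\log\log X$. The primes are Gowers uniform with a saving of $\exp(-(\log X)^c)$, which absorbs this loss.

The difficulty in proving Theorem~\ref{thm:vN} is that $\cC_k$ is far from translation invariant, so the usual van der Corput argument is unavailable. We instead sort the digit positions by residue class, which writes $n$ as a sum of independent pieces. Green used this decomposition for Weyl sums \cite{GreenWaring}. Each application of Cauchy--Schwarz consumes one piece, and we arrive at a box average whose sides are very sparse. However, each piece has digits at every scale, so a sum of $O(\log k)$ copies of it is essentially flat at scale $X$. Positivity lets us pass to such sums at the price of an exponent $O(\log k)$ per side. This last step is similar in spirit to the path trick of Bhangale, Khot and Minzer \cite{BKM}.

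For polynomial patterns we combine this argument with Bergelson's PET induction \cite{Bergelson} and with concatenation. The latter was introduced by Tao and Ziegler \cite{TZConcat} and made quantitative by Peluse and Prendiville \cite{PP}. We follow the version of Kravitz, Kuca and Leng \cite{KKL}, which Green and Sawhney adapted to general measures \cite{GS}.

Section~\ref{sec:prelim} collects the preliminaries. Section~\ref{sec:linear} treats linear configurations, and Section~\ref{sec:poly} completes the proof of Theorem~\ref{thm:vN}. The asymptotic formulae are proved in Section~\ref{sec:main}, and the weights are removed in Section~\ref{sec:primes}. The appendix proves a Diophantine lemma.

\section{Preliminaries}\label{sec:prelim}

Constants may depend on $b$, $\cD$, the polynomials, $\varepsilon$ and any other fixed parameters, but never on $k$, $N$ or $Y$. The constants $c,C>0$ may change from line to line, and $k$ is assumed large. We write $e(\theta)=\exp(2\pi i\theta)$, and $\|\theta\|$ is the distance from $\theta$ to $\Z$.

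\subsection{Digits and strands}

We regard $n\in\cC_k$ as a uniform random variable, so that its digits $a_0,\dots,a_{k-1}$ are independent. For $0\le i<S$ put
\[
 u_i:=\sum_{\substack{0\le j<k\\ j\equiv i\ (\mathrm{mod}\ S)}}a_jb^j .
\]
These variables are independent, and $n=u_0+\dots+u_{S-1}$. A \emph{strand of spacing $S$} is any random variable distributed like one of the $u_i$. For each $D\ge1$, it is a sum of $D$ independent strands of spacing $SD$. Put
\begin{equation}\label{eq:BJ}
 B:=b^S,\qquad J:=\lfloor k/S\rfloor,\qquad\text{so that}\qquad X/B\le B^J\le X .
\end{equation}
A strand then has the form $b^i\sum_{l\ge0}a'_lB^l$, with $J$ or $J+1$ independent digits $a'_l\in\cD$.

If $g'$ is a difference of two elements of $\cD$, then
\begin{equation}\label{eq:onedigit}
 \bigl|\E_{a\in\cD}\,e(a\theta)\bigr|^2=1-\frac2{r^2}\sum_{a,a'\in\cD}\sin^2\pi(a-a')\theta
 \le\exp\bigl(-\|g'\theta\|^2/r^2\bigr).
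\end{equation}
We need two standard facts about residue classes; compare \cite{EMS,HRY}.

\begin{lemma}[Residue classes]\label{lem:residue}
Let $2\le q\le X$, let $a\in\Z$, and put $\gamma=\log2/(2\log b)\le1/2$.
\begin{enumerate}
\item[(i)] We have $\PP(n\equiv a\bmod q)\le2q^{-\gamma}$.
\item[(ii)] If $(q,bg)=1$, then $\PP(n\equiv a\bmod q)=1/q+O(\exp(-ck/\log q))$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), fix all but the lowest $j=\lfloor\log_bq\rfloor$ digits. The $r^j$ remaining values of $n$ are distinct modulo $q$.

For (ii), it suffices to bound $\E\,e(hn/q)$ when $q\nmid h$. Some difference $g'$ of two digits satisfies $q\nmid g'h$. The numbers $\delta_j=\|g'hb^j/q\|$ are then all at least $1/q$, and $\delta_{j+1}=b\delta_j$ whenever $\delta_j<1/(2b)$. Hence any $\lceil\log_bq\rceil+1$ consecutive indices include one with $\delta_j\ge1/(2b)$. Now apply \eqref{eq:onedigit} to each digit.
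\end{proof}

\subsection{Kernels and box averages}

The \emph{kernel} of a finitely supported integer random variable $v$ is the law $\nu$ of $v-v'$, where $v'$ is an independent copy of $v$. Its Fourier transform $\widehat\nu(\theta)=|\E\,e(v\theta)|^2$ lies in $[0,1]$, so
\[
 \nu(h)\le\nu(0)=\int_0^1\widehat\nu(\theta)\,d\theta\qquad(h\in\Z).
\]
Convolutions of kernels are kernels. So is the dilate $\lambda\cdot\nu$, the law of $\lambda(v-v')$, for any $\lambda\in\Z$. The uniform variable on $\{1,\dots,H\}$ has the Fej\'er kernel $F_H(h)=(H-|h|)_+/H^2$.

Until the end of Section~\ref{sec:poly}, the letters $f,f_i$ denote functions $\Z/N\Z\to[-1,1]$, and $x$ is uniform in $\Z/N\Z$. Put $\Delta_hf(x)=f(x)f(x+h)$. For kernels $\nu_1,\dots,\nu_s$, define
\[
 \Box(f;\nu_1,\dots,\nu_s):=\E_x\,\E_{h_1\sim\nu_1}\cdots\E_{h_s\sim\nu_s}\,\Delta_{h_1}\cdots\Delta_{h_s}f(x).
\]
This is symmetric in the kernels, and $U_{s,H}(f)=\Box(f;F_H,\dots,F_H)$. We have
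\begin{align}
 \Box(f;\nu_1,\dots,\nu_s)&=\sum_{h\in\Z}\nu_1(h)\,\Box(\Delta_hf;\nu_2,\dots,\nu_s)\label{eq:physical}\\
 &=\sum_{\theta\in N^{-1}\Z/\Z}\tau(\theta)\,\widehat{\nu_1}(\theta),\label{eq:spectral}
\end{align}
where $\tau(\theta)=\E_{h_2,\dots,h_s}|\E_x\,e(x\theta)\Delta_{h_2}\cdots\Delta_{h_s}f(x)|^2$. The weights $\tau(\theta)$ are nonnegative, do not depend on $\nu_1$, and have sum at most $1$. In particular, box averages with $s\ge1$ lie in $[0,1]$.

We use the Cauchy--Schwarz inequality in its iterated form; see \cite[Appendix B]{GTLinear}. Let $v=(v_1,\dots,v_t)$ have independent coordinates, let $\Phi$ be real, and suppose that $|\Phi_a|\le1$ and $\Phi_a$ does not depend on $v_a$. Then
\begin{equation}\label{eq:CS}
 \Bigl|\E\,\Phi(v)\prod_{a=1}^t\Phi_a(v)\Bigr|^{2^t}\le\E\prod_{\omega\in\{0,1\}^t}\Phi(v_1^{\omega_1},\dots,v_t^{\omega_t}),
\end{equation}
where $v^0,v^1$ are independent copies of $v$. A consequence is
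\begin{equation}\label{eq:GCS}
 \Bigl|\E_x\,\E_{h_a\sim\nu_a}\prod_{\omega\in\{0,1\}^t}f_\omega(x+\omega\cdot h)\Bigr|^{2^t}\le\Box(f_0;\nu_1,\dots,\nu_t).
\end{equation}
To see this, write $h_a=v_a^1-v_a^0$, shift $x$ by $\sum_av_a^0$, and apply \eqref{eq:CS} in the variables $v_a^0$.

\begin{lemma}[Changing one kernel]\label{lem:change}
Let $s\ge2$, fix $f$ and $\nu_2,\dots,\nu_s$, and abbreviate $\Box(\nu)=\Box(f;\nu,\nu_2,\dots,\nu_s)$.
\begin{enumerate}
\item[(i)] For every integer $T\ge1$ we have $\Box(\nu)^T\le\Box(\nu^{*T})$.
\item[(ii)] Suppose that $H\mid M$, that $\nu$ is supported in $[-M,M]$, and that $\nu(0)\le K/M$. Then $\Box(\lambda\cdot\nu)\le4K\,\Box(\lambda\cdot F_H)$ for every $\lambda\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is H\"older's inequality applied to \eqref{eq:spectral}. In (ii) we have $\nu\le4KF_{2M}$ pointwise. The terms of \eqref{eq:physical} are nonnegative because $s\ge2$, so $\Box(\lambda\cdot\nu)\le4K\,\Box(\lambda\cdot F_{2M})$. An interval of length $2M$ is a disjoint union of intervals of length $H$, whence $\widehat F_{2M}\le\widehat F_H$. Now use \eqref{eq:spectral}.
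\end{proof}

\subsection{Gowers uniformity of the primes}

Set $w:=\exp((\log X)^{1/20})$. Call $\beta$ \emph{exceptional} if it is a real zero of $L(s,\chi)$ with $\beta\ge1-c_0/\log w$, where $\chi$ is a primitive real character of conductor $q_0\le w$ and $c_0$ is a small absolute constant. By the Landau--Page theorem there is at most one such pair $(\beta,\chi)$. For $m\ge1$ put
\[
 \Lambda_w(m):=\prod_{p\le w}\frac p{p-1}\1_{p\nmid m},\qquad
 \tL(m):=\Lambda_w(m)\bigl(1-\chi(m)m^{\beta-1}\bigr),
\]
with $\tL:=\Lambda_w$ if there is no exceptional zero. For finitely supported real $\varphi$, the Gowers norm is given by $\|\varphi\|_{U^s}^{2^s}=\sum_{y,h_1,\dots,h_s\in\Z}\Delta_{h_1}\cdots\Delta_{h_s}\varphi(y)$. For an interval $I$ we write $\|\varphi\|_{U^s(I)}=\|\varphi\1_I\|_{U^s}/\|\1_I\|_{U^s}$.

The next theorem is our only deep input. Both parts rest on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}.

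\begin{theorem}\label{thm:input}
Let $s\ge2$ and $\eta>0$. There is $c>0$ such that the following hold for $y\ge3$.
\begin{enumerate}
\item[(a)] \textup{(Leng \cite{Leng}; see \cite[Proposition 4.6]{MTW}.)} If $\exp((\log\log y)^{1/c})\le w\le\exp((\log y)^{1/10})$, then
\[
 \|\Lambda-\tL\|_{U^s([1,y])}\ll\exp(-(\log w)^c).
\]
\item[(b)] \textup{(Ter\"av\"ainen \cite[Theorem 1.1]{Ter}.)} If $2\le y^{5/8+\eta}\le h\le y$ and $2\le w\le\exp((\log y)^{1/10})$, then
\[
 \|\Lambda-\tL\|_{U^s((y,y+h])}\ll w^{-c}+\exp(-(\log y)^c).
\]
\end{enumerate}
\end{theorem}

\begin{lemma}[Local uniformity]\label{lem:local}
Let $s\ge2$ and $H=X^{d_0}$, let $Y$ satisfy \eqref{eq:range}, and let $N>Y+(s+1)H$. For an interval $I\subset[1,Y]$, regard $f=(\Lambda-\tL)\1_I/(C\log X)$ as a function on $\Z/N\Z$, with $C$ so large that $|f|\le1$. Then $U_{s,H}(f)\ll\exp(-(\log X)^c)$.
\end{lemma}

\begin{proof}
We first claim that every interval $I'\subset[1,Y]$ of length at most $(s+1)H$ satisfies
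\begin{equation}\label{eq:short}
 \|(\Lambda-\tL)\1_{I'}\|_{U^s}^{2^s}\ll H^{s+1}\exp(-(\log X)^c).
\end{equation}
Choose $\eta>0$ so that $H_0:=HX^{-\eta}\ge Y^{5/8+\eta}$. Split $I'$ into its part below $H_0$ and $O(\log X)$ intervals $(y,y+h]$ with $y\ge H_0$ and $h\le y$. Pieces of length at most $H_0$ are bounded trivially, and the others by Theorem~\ref{thm:input}(b). The triangle inequality gives \eqref{eq:short}. If $Y\ll H$, one may instead write $I'$ as a difference of two initial intervals and apply part (a) to those longer than $H_0$.

For $\varphi:\Z\to\mathbb R$ put
\[
 \mathcal B_\varphi(y)=\E_{v^0,v^1\in\{1,\dots,H\}^s}\prod_\omega\varphi(y+v_1^{\omega_1}+\dots+v_s^{\omega_s}).
\]
This is an average of squares, hence nonnegative. If $\varphi$ is finitely supported, then
\[
 \sum_{y\in\Z}\mathcal B_\varphi(y)=\sum_{y,h_1,\dots,h_s}\prod_{i=1}^sF_H(h_i)\prod_\omega\varphi(y+\omega\cdot h)\le H^{-s}\|\varphi\|_{U^s}^{2^s}.
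\]
For the inequality, insert $F_H(h_i)=\int_0^1\widehat F_H(\theta)e(\theta(y+h_i))e(-\theta y)\,d\theta$ and recall that $\int_0^1\widehat F_H=1/H$. Then apply the Gowers--Cauchy--Schwarz inequality and the invariance of the $U^s$ norm under linear phases.

View $f$ as $N$-periodic and let $\varphi_x(y)=f(x+y)\1_{1\le y\le(s+1)H}$. Then
\[
 U_{s,H}(f)=\E_x\frac1H\sum_{y=1}^H\mathcal B_{\varphi_x}(y)\le H^{-s-1}\max_x\|\varphi_x\|_{U^s}^{2^s}.
\]
Each $\varphi_x$ is a translate of $(\Lambda-\tL)\1_{I'}/(C\log X)$ for some $I'$ as above, so \eqref{eq:short} finishes the proof.
\end{proof}

\section{Linear configurations with restricted-digit difference}\label{sec:linear}

Fix a spacing $S$, define $B$ and $J$ by \eqref{eq:BJ}, and put
\[
 T:=\lceil r^2B^4\log k\rceil .
\]

\begin{lemma}[Flattening a strand]\label{lem:flatten}
If $\nu$ is the kernel of a strand of spacing $S$, then $\nu^{*T}(0)\ll1/X$.
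\end{lemma}

\begin{proof}
Write the strand as $b^i\sum_la_l'B^l$, and let $g'\ge1$ be a difference of two digits. By \eqref{eq:onedigit} and the measure-preserving substitution $\alpha=g'b^i\theta\bmod1$,
\[
 \nu^{*T}(0)=\int_0^1\widehat\nu(\theta)^T\,d\theta\le\int_0^1\exp\Bigl(-\frac T{r^2}\sum_{l=0}^{J-1}\|B^l\alpha\|^2\Bigr)d\alpha .
\]
Expand $\alpha=\sum_{l\ge0}\alpha_lB^{-l-1}$ in base $B$. If $\alpha_l\ne\alpha_{l+1}$, then $\|B^l\alpha\|\ge B^{-2}$, and the $l$th factor of the integrand is at most $1/k$. Under Lebesgue measure the events $\alpha_l=\alpha_{l+1}$ are independent, each of probability $1/B$. The integral is therefore at most
\[
 \Bigl(\frac1B+\frac1k\Bigr)^J\le B^{-J}\exp(B)\ll\frac1X.\qedhere
\]
\end{proof}

\begin{proposition}[Replacing strands by intervals]\label{prop:linear}
Let $t\ge2$, let $v_1,\dots,v_t$ be independent strands of spacing $S$, and put $z=v_1+\dots+v_t$. Uniformly in the integers $\lambda_a,\mu_a$,
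\[
 \Bigl|\E_x\E_z\,f(x)\prod_{a=1}^tf_a(x+\lambda_az+\mu_a)\Bigr|^{(2T)^t}\ll T^t\,\Box(f;\lambda_1\cdot F_X,\dots,\lambda_t\cdot F_X).
\]
\end{proposition}

\begin{proof}
Call the average $\mathcal I$, and let $\nu_a$ be the kernel of $v_a$. Replace $x$ by $x-\sum_a\lambda_av_a$. The argument of $f_a$ no longer involves $v_a$, so \eqref{eq:CS} and Jensen's inequality in $x$ give
\[
 |\mathcal I|^{2^t}\le\Box(f;\lambda_1\cdot\nu_1,\dots,\lambda_t\cdot\nu_t).
\]
Applying Lemma~\ref{lem:change}(i) to each kernel in turn, we obtain
\[
 |\mathcal I|^{(2T)^t}\le\Box(f;\lambda_1\cdot\nu_1^{*T},\dots,\lambda_t\cdot\nu_t^{*T}).
\]
Each $\nu_a^{*T}$ is supported in $[-TX,TX]$. By Lemma~\ref{lem:flatten}, it satisfies the hypotheses of Lemma~\ref{lem:change}(ii) with $H=X$, $M=TX$ and $K\ll T$. We apply that lemma $t$ times.
\end{proof}

\begin{remark}
For fixed nonzero $\lambda_a$, Lemma~\ref{lem:change}(ii) bounds the box average on the right by $O(U_{t,X}(f))$. A reader interested only in arithmetic progressions may therefore go directly to \eqref{eq:signed}.
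\end{remark}

\section{Polynomial configurations}\label{sec:poly}

Throughout this section the polynomials and $H=X^{d_0}$ are as in Theorem~\ref{thm:vN}.

\subsection{Reduction to linear configurations}

We run the PET induction, using one strand at each step.

\begin{proposition}[Linearization]\label{prop:PET}
There are integers $m\ge0$ and $t\ge2$, and nonzero integer polynomials $L_1,\dots,L_t$ in $2m$ variables, each of total degree at least $d_0-1$, which depend only on the $P_i$ and have the following property. Let $S=m+t$, and let $\mathbf y$ consist of two copies of each of the strands $u_0,\dots,u_{m-1}$ of spacing $S$, all independent. With $T$ as in Section~\ref{sec:linear},
\[
 \Bigl|\E_x\E_n\prod_{i=1}^\ell f_i(x+P_i(n))\Bigr|^{2^m(2T)^t}\ll T^t\,\E_{\mathbf y}\,\Box\bigl(f_1;L_1(\mathbf y)\cdot F_X,\dots,L_t(\mathbf y)\cdot F_X\bigr).
\]
\end{proposition}

\begin{proof}
A \emph{system} is a finite family $(Q_a)$ of at least two polynomials in $z$, with coefficients in a polynomial ring $\Z[\mathbf y]$, together with a marked index $*$. Leading terms always refer to $z$. Let $\delta(a,a')$ be the degree in $z$ of $Q_a-Q_{a'}$, the zero polynomial having degree $0$. Then $\delta(a,a'')\le\max(\delta(a,a'),\delta(a',a''))$.

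Call the system \emph{good} if, for every $a\ne*$, we have $\delta(a,*)\ge1$ and the leading coefficient of $Q_a-Q_*$ has total degree at least $d_0-\delta(a,*)$. The system $(P_i)$, marked at $1$, is good. Let $D=\max\delta(a,a')$ be the \emph{diameter}. A \emph{pivot} is an index $o$ with $\delta(o,*)=D$; one always exists.

\medskip\noindent\textbf{Step 1: Differencing preserves goodness.}
Suppose that the system is good, that $D\ge2$, and that $o$ is a pivot. Introduce new parameters $y_0,y_1$ and form the system
\[
 Q_{(a,\omega)}(z):=(Q_a-Q_o)(z+y_\omega),\qquad\delta(a,o)\ge1,\quad\omega\in\{0,1\},
\]
marked at $(*,0)$. Let $(a,\omega)\ne(*,0)$. If $\omega=0$, or if $Q_a-Q_o$ and $Q_*-Q_o$ have different leading terms, then $a\ne*$ and $Q_{(a,\omega)}-Q_{(*,0)}$ has the same leading term as $Q_a-Q_*$.

Otherwise $\omega=1$, and the two polynomials share a leading term $Lz^D$, where $\deg L\ge d_0-D$. Then $Q_{(a,1)}-Q_{(*,0)}$ has degree $D-1\ge1$ and leading coefficient $DL(y_1-y_0)+L'$, with $L'$ free of $y_0,y_1$. This coefficient has total degree at least $d_0-D+1$. Thus the new system is good.

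\medskip\noindent\textbf{Step 2: Termination.}
Let $\pi_j$ be the number of distinct leading coefficients among those $Q_a-Q_o$ that have degree $j\ge1$. Order the sequences $(\dots,\pi_2,\pi_1)$ lexicographically, with larger $j$ taking precedence. This is a well-ordering, so it is enough to find a pivot of the new system with a smaller sequence. The new diameter is at most $D$. Let $j$ be least with $\pi_j>0$.

Suppose that some $a'$ has $\delta(a',o)=j$ and $\delta(a',*)=D$. Then $(a',0)$ is a pivot of the new system. Subtracting $Q_{(a',0)}$ does not change leading terms of degree greater than $j$. In degree $j$ it cancels one leading coefficient and keeps the others distinct. Hence $\pi_j$ drops by one and the higher entries are unchanged.

If there is no such $a'$, then $j=D$, since $\delta(a',o)<D$ forces $\delta(a',*)=D$. Moreover, all the new polynomials then have the same leading term as $Q_*-Q_o$. So the diameter drops, and any pivot gives a smaller sequence.

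After some number $m$ of steps we reach a good system of diameter $1$. Number its unmarked indices $1,\dots,t$. Then $Q_a-Q_*=L_a(\mathbf y)z+M_a(\mathbf y)$, with $L_a\ne0$ and $\deg L_a\ge d_0-1$. If $t=1$, we repeat the unmarked polynomial and attach the constant function $1$ to the copy. Thus we may take $t\ge2$.

\medskip\noindent\textbf{Step 3: The inequalities.}
Put $S=m+t$ and $z_j=u_j+\dots+u_{S-1}$, so that $z_0=n$. Let $(Q_a)$ be the system after $j$ steps, and define
\[
 \mathcal I_j:=\E_{\mathbf y}\E_{z_j}\E_x\prod_af_a(x+Q_a(z_j)),\qquad f_{(a,\omega)}:=f_a .
\]
Here the two parameters introduced at step $i+1$ are independent copies of $u_i$. For $j<m$, replace $x$ by $x-Q_o(z_j)$ and write $z_j=z_{j+1}+u_j$. The factors with $\delta(a,o)=0$ do not involve $u_j$. Cauchy--Schwarz in the variables $(x,\mathbf y,z_{j+1})$ removes these factors and duplicates $u_j$. This gives $\mathcal I_j^2\le\mathcal I_{j+1}$, and hence $|\mathcal I_0|^{2^m}\le|\mathcal I_m|$.

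In $\mathcal I_m$ the marked function is $f_1$, and $z_m$ is a sum of $t$ independent strands. Replace $x$ by $x-Q_*(z_m)$, apply Proposition~\ref{prop:linear} for each $\mathbf y$, and use Jensen's inequality.
\end{proof}

\subsection{Concatenation}

The kernels $L_a(\mathbf y)\cdot F_X$ are sparse and depend on one another. The next lemma replaces each by a convolution of independent copies. It is a form of the concatenation argument of \cite{KKL}, and we include the proof for completeness.

\begin{lemma}[Concatenation]\label{lem:concat}
For each $t\ge1$ there are $t'\ge t$ and $C$, depending only on $t$, with the following property. Given a random tuple of kernels $(\nu_1,\dots,\nu_t)$ on a finite probability space, there is another, $(\tilde\nu_1,\dots,\tilde\nu_{t'})$, such that
\[
 \bigl(\E\,\Box(f;\nu_1,\dots,\nu_t)\bigr)^C\le\E\,\Box(f;\tilde\nu_1,\dots,\tilde\nu_{t'})
\]
for all $f$, and each $\tilde\nu_a$ is distributed as the convolution of two independent copies of some $\nu_j$.
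\end{lemma}

\begin{proof}
Let $(\nu,\mathbf K)$ be a random tuple of $1+q$ kernels, and let $(\nu',\mathbf K')$ be an independent copy. We claim that
\begin{equation}\label{eq:move}
 \bigl(\E\,\Box(f;\nu,\mathbf K)\bigr)^{2\cdot4^q}\le\E\,\Box(f;\nu*\nu',\mathbf K,\mathbf K').
\end{equation}
We have $\Box(f;\nu,\mathbf K)=\E_xf(x)G(x)$, where
\[
 G(x)=\E_{h\sim\nu}\,\E_{y\sim\mathbf K}\,f(x+h)\prod_{\omega\in\{0,1\}^q\setminus\{0\}}\Delta_hf(x+\omega\cdot y).
\]
Define $G'$ in the same way from the copy. By Cauchy--Schwarz in $x$,
\[
 \bigl(\E\,\Box(f;\nu,\mathbf K)\bigr)^2\le\E\,\E_xG(x)G'(x).
\]
For $q=0$ this is \eqref{eq:move}. For $q\ge1$, fix the kernels and $h,h'$. The remaining average has the form \eqref{eq:GCS} for the $2q$ kernels $\mathbf K,\mathbf K'$, with $f_0(x)=f(x+h)f(x+h')$. It is therefore at most $\Box(\Delta_{h'-h}f;\mathbf K,\mathbf K')^{1/4^q}$. Since $h'-h$ has law $\nu*\nu'$, Jensen's inequality and \eqref{eq:physical} give \eqref{eq:move}. Applying \eqref{eq:move} to derivatives of $f$ and using Jensen's inequality again, we may append the same fixed kernels to both sides.

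Now take independent copies $(\nu_1^{(i)},\dots,\nu_t^{(i)})$, $i\ge1$, of the given tuple. We consider lists whose entries are either \emph{single}, of the form $\nu_j^{(i)}$, or \emph{double}, of the form $\nu_j^{(i)}*\nu_j^{(i')}$ with $i\ne i'$. Start with the list $\nu_1^{(1)},\dots,\nu_t^{(1)}$.

If the list has a single entry $\nu=\nu_j^{(i)}$, condition on all copies except the $i$th and apply \eqref{eq:move}. Here $\mathbf K$ consists of the other entries that involve $i$, the remaining entries are the fixed kernels, and the primed copy receives an unused index $i'$. The result is a list of the same kind, and it is no shorter.

Let $m_i$ be the number of single entries with index $i$. The move replaces $m_i$ by two counts equal to $m_i-1$ and leaves the other counts unchanged. So it lowers $\sum_i(2^{m_i}-1)$ by one. After $2^t-1$ moves every entry is double.
\end{proof}

\subsection{Proof of the von Neumann inequality}

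To show that the concatenated kernels are usually flat, we use the following lemma. It is proved in Appendix~\ref{app}.

\begin{lemma}[Small fractional parts along strands]\label{lem:dioph}
Let $L$ be a nonzero integer polynomial of total degree $D$, and let $\mathbf y$ be a tuple of independent strands of spacing $S$. There is $C=C(L,b,S)$ such that, if $Q\ge2$ and
\[
 \PP\bigl(\|\theta L(\mathbf y)\|\le Q/X\bigr)\ge1/Q,
\]
then $\|q\theta\|\le Q^CX^{-D-1}$ for some integer $1\le q\le Q^C$.
\end{lemma}

\begin{corollary}\label{cor:flat}
In this setting, let $R>2C$ be fixed, and let $\nu$ be the convolution of $R$ independent copies of the random kernel $L(\mathbf y)\cdot F_X$. Then $\E\,\nu(0)\ll X^{-D-1}$.
\end{corollary}

\begin{proof}
By independence, $\E\,\nu(0)=\int_0^1\Phi(\theta)^R\,d\theta$, where $\Phi(\theta)=\E\,\widehat F_X(\theta L(\mathbf y))$. Since $\widehat F_X(\alpha)\le\min(1,(2X\|\alpha\|)^{-2})$, the inequality $\Phi(\theta)>2/Q$ implies the hypothesis of Lemma~\ref{lem:dioph}. The set of such $\theta$ therefore has measure at most $2Q^{2C}X^{-D-1}$. Now sum over the ranges $2/Q<\Phi\le4/Q$ with $Q=4,8,16,\dots$.
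\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vN}]
Take $m$, $t$ and $L_1,\dots,L_t$ from Proposition~\ref{prop:PET}. Choose a power of two $R$ so large that Corollary~\ref{cor:flat} applies to every $L_a$. After $\log_2R$ applications of Lemma~\ref{lem:concat}, we have
\[
 \Bigl(\E_{\mathbf y}\,\Box\bigl(f_1;L_1(\mathbf y)\cdot F_X,\dots,L_t(\mathbf y)\cdot F_X\bigr)\Bigr)^C\le\E\,\Box(f_1;\tilde\nu_1,\dots,\tilde\nu_s)
\]
with $2\le s\ll1$. Each $\tilde\nu_j$ is distributed as a convolution of $R$ independent copies of some $L_a(\mathbf y)\cdot F_X$. It is supported in $[-M_j,M_j]$, where $M_j=C_0X^{\deg L_a+1}$ and $C_0$ is a fixed integer. Since $\deg L_a\ge d_0-1$, we have $H\mid M_j$.

Let $K\ge1$. By Corollary~\ref{cor:flat} and Markov's inequality, $\tilde\nu_j(0)\le K/M_j$ for all $j$ outside an event of probability $O(1/K)$. Lemma~\ref{lem:change}(ii) then gives
\[
 \E\,\Box(f_1;\tilde\nu_1,\dots,\tilde\nu_s)\ll K^{-1}+K^sU_{s,H}(f_1).
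\]
Optimizing $K$ bounds this by $O(U_{s,H}(f_1)^{1/(s+1)})$. We insert this into Proposition~\ref{prop:PET} and take roots. As $(T^t)^{1/(2T)^t}\ll1$, we obtain
\begin{equation}\label{eq:signed}
 \Bigl|\E_x\E_n\prod_{i=1}^\ell f_i(x+P_i(n))\Bigr|\ll U_{s,H}(f_1)^{1/E},\qquad 1\le E\ll(\log k)^t,
\end{equation}
where $E$ does not depend on the functions.

It remains to move the absolute value inside. Put $\Phi_n(x)=\prod_if_i(x+P_i(n))$. The term $\theta=0$ in \eqref{eq:spectral} shows that $|\E_x\Phi_n(x)|^2\le\Box(\Phi_n;F_H)$. By \eqref{eq:signed}, Jensen's inequality and \eqref{eq:physical},
\begin{align*}
 \bigl(\E_n|\E_x\Phi_n(x)|\bigr)^2&\le\E_{h\sim F_H}\E_x\E_n\prod_{i=1}^\ell\Delta_hf_i(x+P_i(n))\\
 &\ll\E_{h\sim F_H}U_{s,H}(\Delta_hf_1)^{1/E}\le U_{s+1,H}(f_1)^{1/E}.
\end{align*}
This proves the theorem, with $s+1$ in place of $s$.
\end{proof}

\section{Evaluation of the main term}\label{sec:main}

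We now assume the hypotheses of Theorem~\ref{thm:HL}. Let $\widetilde\cR(n)$ be defined like $\cR(n)$, with $\tL$ in place of $\Lambda$.

\subsection{Passing to the model}

\begin{proposition}\label{prop:transfer}
We have $\E_n|\cR(n)-\widetilde\cR(n)|\ll Y\exp(-(\log X)^c)$.
\end{proposition}

\begin{proof}
Since $H\le X^d\le Y$ and $P_i(n)\ll X^d$, we may choose $N\asymp Y$ so large that Lemma~\ref{lem:local} applies and the sums over $m$ can be computed in $\Z/N\Z$ without wraparound. Telescoping writes $\cR(n)-\widetilde\cR(n)$ as a sum of $\ell$ correlations. In the $i$th of these, the $i$th function is $(\Lambda-\tL)\1_{I_i}$, and all the functions are $O(\log X)$. Normalize them, and apply Theorem~\ref{thm:vN} with $P_i$ in the role of $P_1$. By Lemma~\ref{lem:local}, the total is
\[
 \ll N(\log X)^\ell\exp\bigl(-(\log X)^c/(\log k)^C\bigr).
\]
Since $\log k\ll\log\log X$, the claim follows on reducing $c$.
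\end{proof}

\subsection{Correlations of the model}

We handle the model by the sieve and Weil's bound, as in \cite{TT,MTW}. Let $\Pi=\prod_{i<j}(P_i-P_j)$. This is a fixed nonzero polynomial, so it has $O(1)$ roots modulo each prime. If $p\nmid\Pi(n)$, then $\varrho_p(n)=\ell$. Writing $\sigma_p(n)=1+\epsilon_p(n)$ and $\bar\sigma_p=1+\bar\epsilon_p$, we therefore have
\begin{equation}\label{eq:eps}
 \epsilon_p(n)\ll p^{-2}+p^{-1}\1_{p\mid\Pi(n)},\qquad\bar\epsilon_p\ll p^{-2}.
\end{equation}
If $n\in\cC_k$ and $\Pi(n)\ne0$, then $\Pi(n)$ has $O(\log X/\log\log X)$ prime factors. Together with Mertens' theorem, this gives
\begin{equation}\label{eq:trunc}
 \fS(n)=\Bigl(1+O\Bigl(\frac{\log X}w\Bigr)\Bigr)\prod_{p\le w}\sigma_p(n)\ll(\log X)^\ell .
\end{equation}

\begin{proposition}\label{prop:model}
We have
\[
 \E_n|\widetilde\cR(n)-\fS(n)\cV(n)|\ll Y\exp(-(\log X)^c)+Y(\log X)^\ell q_0^{-c},
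\]
where the last term is omitted if there is no exceptional zero.
\end{proposition}

\begin{proof}
The roots of $\Pi$ contribute $O(2^{-k}Y(\log X)^\ell)$. So fix $n$ with $\Pi(n)\ne0$, and put $h_i=P_i(n)$. For an interval $I$ of at most $Y$ integers, a modulus $q\le w$ and a residue $a$, we have
\begin{equation}\label{eq:sieve}
 \sum_{\substack{m\in I\\ m\equiv a\ (q)}}\prod_{i=1}^\ell\Lambda_w(m+h_i)
 =\frac{|I|}q\Bigl(\frac q{\phi(q)}\Bigr)^\ell\1_{(\prod_i(a+h_i),\,q)=1}\prod_{\substack{p\le w\\ p\nmid q}}\sigma_p(n)
 +O\bigl(Y\exp(-\sqrt{\log X})\bigr).
\end{equation}
Indeed, we are sifting out $\varrho_p(n)\le\ell$ classes for each prime $p\le w$ with $p\nmid q$. If $\varrho_p(n)=p$ for one of these primes, then the sum and the main term both vanish. Otherwise we apply the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} in dimension $\ell$, with level $X^{1/4}$. The relative error is $O(\exp(-\log X/(4\log w)))$, and the remainder terms total $O(X^{1/2})$.

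The variable $m$ in $\widetilde\cR(n)$ runs over an interval of $\cV(n)$ integers. Expand the product of the factors $1-\chi(m+h_i)(m+h_i)^{\beta-1}$. By \eqref{eq:sieve} with $q=1$ and by \eqref{eq:trunc}, the term without characters equals $\fS(n)\cV(n)+O(Y\exp(-(\log X)^c))$.

Each other term corresponds to a nonempty set $\mathcal J\subset\{1,\dots,\ell\}$. The weight $\prod_{j\in\mathcal J}(m+h_j)^{\beta-1}$ is monotone and lies in $[0,1]$, so partial summation removes it. Summing \eqref{eq:sieve} over the classes modulo $q_0$ bounds the term by
\[
 O\bigl(Y(\log X)^\ell|\Sigma(n)|+Yw\exp(-\sqrt{\log X})\bigr),
\]
where
\[
 \Sigma(n):=\frac1{q_0}\sum_{a\bmod q_0}\prod_{j\in\mathcal J}\chi(a+h_j)\prod_{i\notin\mathcal J}\chi(a+h_i)^2 .
\]
The odd part $q_1$ of $q_0$ is squarefree, and $q_0\le8q_1$. The average $\Sigma(n)$ factors over the primes dividing $q_0$, and each factor has modulus at most $1$. If $p\mid q_1$ and $p\nmid\Pi(n)$, then the $h_i$ are distinct modulo $p$, and Weil's bound shows that the factor is $O(p^{-1/2})$. With $\omega(\cdot)$ counting prime factors, it follows that
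\[
 |\Sigma(n)|\le C^{\omega(q_1)}\bigl(\gcd(q_1,\Pi(n))/q_1\bigr)^{1/2}.
\]
For $q\mid q_1$, Lemma~\ref{lem:residue}(i) gives $\PP(q\mid\Pi(n))\ll C^{\omega(q)}q^{-\gamma}$. Since $\gamma\le1/2$,
\[
 \E_n|\Sigma(n)|\ll C^{\omega(q_1)}\sum_{q\mid q_1}(q/q_1)^{1/2}q^{-\gamma}\ll C^{\omega(q_1)}q_1^{-\gamma}\ll q_0^{-\gamma/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HL}]
By Siegel's theorem, $1-\beta\gg_\eta q_0^{-\eta}$ for every $\eta>0$. As $1-\beta\le c_0/\log w$, the conductor $q_0$ exceeds any fixed power of $\log X$ when $k$ is large. Now combine Propositions~\ref{prop:transfer} and~\ref{prop:model}.
\end{proof}

\subsection{Averaging the singular series}

\begin{proposition}\label{prop:average}
For a fixed Lipschitz function $\Psi:[0,1]\to\mathbb R$,
\[
 \E_n\,\fS(n)\Psi(n/X)=\Sbar\,\E\,\Psi(\xi)+O\bigl(\exp(-c\sqrt{\log X})\bigr).
\]
\end{proposition}

\begin{proof}
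Put $k'=\lfloor k/2\rfloor$ and write $n=a_0+bn'+n''$, where $n'\in\cC_{k'}$ and $n''=\sum_{j>k'}a_jb^j$. The three parts are independent. We have
\[
 \Psi(n/X)=\Psi(n''/X)+O(X^{-1/2}),\qquad\E\,\Psi(n''/X)=\E\,\Psi(\xi)+O(X^{-1/2}).
\]
For $p\mid b$ we have $\sigma_p(n)=\sigma_p(a_0)$. For $p\mid g$ all the digits are congruent modulo $p$, so $\sigma_p(n)=\sigma_p(n_k)$. In view of \eqref{eq:trunc}, it suffices to prove that, uniformly in $a_0$ and $n''$,
\begin{equation}\label{eq:generic}
 \E_{n'}\1_{\Pi(n)\ne0}\prod_{p\nmid bg}\sigma_p(n)=\prod_{p\nmid bg}\bar\sigma_p+O\bigl(\exp(-c\sqrt{\log X})\bigr).
\end{equation}

Expand the two products as $\sum_q\epsilon_q(n)$ and $\sum_q\bar\epsilon_q$. Here $q$ runs over squarefree integers coprime to $bg$, and $\epsilon_q,\bar\epsilon_q$ are defined multiplicatively. Let $Z=\exp(c_1\sqrt{\log X})$ with $c_1>0$ small. If $\Pi(n)\ne0$, then $\sum_{p\mid\Pi(n)}p^{-1/2}\ll(\log X/\log\log X)^{1/2}$. Hence \eqref{eq:eps} gives
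\[
 \sum_{q>Z}|\epsilon_q(n)|\le Z^{-1/2}\prod_p\bigl(1+p^{1/2}|\epsilon_p(n)|\bigr)\ll Z^{-1/3}.
\]
In the same way $\sum_{q>Z}|\bar\epsilon_q|\ll Z^{-1/2}$.

For $q\le Z$, the function $\epsilon_q$ is $O(1)$, has period $q$, and has mean $\bar\epsilon_q$. We apply Lemma~\ref{lem:residue}(ii) to $n'$, and note that $\Pi(n)=0$ with probability $O(2^{-k'})$. This gives
\[
 \sum_{q\le Z}\bigl|\E_{n'}\1_{\Pi(n)\ne0}\,\epsilon_q(n)-\bar\epsilon_q\bigr|\ll Z^2\exp(-ck/\log Z)+Z2^{-k'}.
\]
For $c_1$ small enough this proves \eqref{eq:generic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AP}]
Apply Theorem~\ref{thm:HL} with $d=d_0=1$, $Y=X$ and $I_i=[1,X-1]$. Then $\cV(n)=X\Psi(n/X)+O(1)$, where $\Psi(y)=(1-(\ell-1)y)_+$. Proposition~\ref{prop:average} gives the asymptotic formula.

The least point of the support of $\xi$ is $\min\cD/(b-1)$, so $\kappa_\ell>0$ is equivalent to (i). Next, $\varrho_p(n)$ equals $1$ if $p\mid n$ and $\min(p,\ell)$ otherwise. Thus $\sigma_p(n)\ge0$, with equality exactly when $p\le\ell$ and $p\nmid n$. In particular every $\bar\sigma_p$ is positive, and by \eqref{eq:eps} so is the last product in \eqref{eq:Sbar}. The first two factors of \eqref{eq:Sbar} are positive exactly under (ii) and (iii), respectively.
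\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
Take $I_1=[1,Y)$ and $I_i=[1,CY]$ for $i\ge2$, with $C$ so large that $\cV(n)=Y+O(1)$ for all $n\in\cC_k$. Apply Theorem~\ref{thm:HL} with $CY$ and $\varepsilon/2$ in place of $Y$ and $\varepsilon$. Then apply Proposition~\ref{prop:average} with $\Psi=1$.
\end{proof}

\begin{remark}[The error term]\label{rem:siegel}
Only the exceptional zero limits the saving to a power of $\log X$. Suppose that $(1-\beta)\log q_0\gg1$, as asserted in the recent preprint \cite{OpenAI}; see also \cite{Banks}. Then $m^{\beta-1}\ll\exp(-\sqrt{\log X})$ for $m\ge X^{1/2}$, and the character terms in Proposition~\ref{prop:model} are trivially negligible. In that case $(\log X)^{-A}$ may be replaced by $\exp(-(\log X)^c)$ in Theorems~\ref{thm:AP} and~\ref{thm:HL} and in Corollary~\ref{cor:poly}. The results as stated do not use this.
\end{remark}

\section{Unweighted prime configurations}\label{sec:primes}

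\begin{corollary}
Let $b\ge2$, $|\cD|\ge2$ and $\ell\ge2$.
\begin{enumerate}
\item[(a)] The number of $\ell$-term progressions of primes below $X$ with common difference in $\cC_k\setminus\{0\}$ is
\[
 \Bigl(\kappa_\ell\Sbar+O\Bigl(\frac{\log\log X}{\log X}\Bigr)\Bigr)\frac{X|\cC_k|}{(\log X)^\ell}.
\]
\item[(b)] With $O_A(|\cC_k|(\log X)^{-A})$ exceptions, every $n\in\cC_k$ that is divisible by all primes $p\le\ell$ is the common difference of $\gg X(\log X)^{-\ell}$ progressions of $\ell$ primes below $\ell X$.
\end{enumerate}
\end{corollary}

\begin{proof}
For each $n$, only $O(X^{1/2})$ values of $m<X$ make some $m+jn$ a proper prime power.

For (a), discard these pairs $(m,n)$, together with those for which $n=0$ or $m\le X(\log X)^{-\ell-1}$. This removes $O(X|\cC_k|(\log X)^{-\ell-1})$ pairs. Each remaining progression of primes has weight $(\log X)^\ell(1+O(\log\log X/\log X))$, so Theorem~\ref{thm:AP} gives the count.

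For (b), apply Theorem~\ref{thm:HL} with $Y=\ell X$ and $I_i=[1,\ell X-1]$, so that $\cV(n)\ge X$. If $n\ne0$ is divisible by all $p\le\ell$, then
\[
 \fS(n)\ge\prod_{p>\ell}(1-\ell/p)(1-1/p)^{-\ell}\gg1 .
\]
By Markov's inequality, $\cR(n)\gg X$ for all such $n$ outside a set of the stated size. Removing the proper prime powers and dividing by the largest possible weight completes the proof.
\end{proof}

\appendix

\section{Small fractional parts along strands}\label{app}

Lemma~\ref{lem:dioph} is a restricted-digit form of a classical lemma of Vinogradov, and it is related to Green's log-free Weyl estimate \cite[Proposition 2.1]{GreenWaring}. Our hypothesis places $\theta L(\mathbf y)$ in a very short interval, which permits a pigeonhole proof. We begin with one variable.

\begin{lemma}\label{lem:onevar}
Fix $j\ge1$, and let $u$ be a strand of spacing $S$. Suppose that $\alpha,\alpha'\in\mathbb R$, that $Q\ge2$, and that $\PP(\|\alpha u+\alpha'\|\le QX^{-j})\ge1/Q$. Then $\|q\alpha\|\le Q^CX^{-j-1}$ for some $1\le q\le Q^C$, where $C=C(b,S,j)$.
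\end{lemma}

\begin{proof}
Write $u=b^i\sum_la'_lB^l$, with $B$ and $J$ as in \eqref{eq:BJ}. Put $\eta=QX^{-j}$, let $m$ be least with $2^m>Q$, and put $V=B^m\le Q^{O(1)}$. If $4BV^2Q\ge X$, the conclusion is trivial with $q=1$. So we may assume that $m\le J$ and $2BV^2\eta<1/2$.

Let $0\le l\le J-m$. We can fix all digits other than $a'_l,\dots,a'_{l+m-1}$ so that the conditional probability of the event is at least $1/Q>r^{-m}$. Two different choices of these $m$ digits then satisfy the inequality. Subtracting them, we find $1\le q_l\le V$ with
\[
 \|q_lB^lb^i\alpha\|\le2\eta .
\]
Put $q=q_0b^i$, and choose $\vartheta\equiv q\alpha\pmod1$ with $|\vartheta|\le2\eta$. Then $\|q_lB^l\vartheta\|\le2V\eta$ for every such $l$.

We claim that $|B^l\vartheta|\le2V\eta$ for $0\le l\le J-m$. This holds for $l=0$. If it holds for $l-1$, then $|q_lB^l\vartheta|\le2BV^2\eta<1/2$, and therefore
\[
 |B^l\vartheta|\le|q_lB^l\vartheta|=\|q_lB^l\vartheta\|\le2V\eta .
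\]
Taking $l=J-m$ gives $\|q\alpha\|\le2V^2\eta B^{-J}\le2BV^2QX^{-j-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dioph}]
If $D=0$, take $q=|L|$. Otherwise choose a monomial $\prod_iy_i^{D_i}$ of degree $D$ that occurs in $L$. Split each $y_i$ into $D$ independent strands of spacing $SD$, and select $D_i$ of them. Call the selected strands $v_1,\dots,v_D$. Fix all the others so that the conditional probability of $\|\theta L\|\le Q/X$ is at least $1/Q$.

Now $L$ is a polynomial of degree at most $D$ in $v_1,\dots,v_D$. The coefficient $\lambda$ of $v_1\cdots v_D$ is $\prod_iD_i!$ times the coefficient of the chosen monomial, so it is a fixed nonzero integer. Every other monomial omits some $v_i$.

Apply \eqref{eq:CS} to the indicator of the event. With probability at least $Q^{-2^D}$, the inequality holds at all $2^D$ points $(v_1^{\omega_1},\dots,v_D^{\omega_D})$. Taking the alternating sum over these points, and writing $h_i=v_i^1-v_i^0$, we get
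\[
 \PP\bigl(\|\lambda\theta h_1\cdots h_D\|\le2^DQ/X\bigr)\ge Q^{-2^D}.
\]

We show by induction on $j=1,\dots,D+1$ that there are positive integers $q_j,Q_j\le Q^{O(1)}$ with
\[
 \PP\bigl(\|q_j\theta h_j\cdots h_D\|\le Q_jX^{-j}\bigr)\ge1/Q_j .
\]
The case $j=1$ has just been proved. Suppose that the statement holds for some $j\le D$. With probability at least $1/(2Q_j)$, the variables other than $v_j^1$ take values for which the conditional probability is at least $1/(2Q_j)$. For such values, apply Lemma~\ref{lem:onevar} with $u=v_j^1$ and $\alpha=q_j\theta h_{j+1}\cdots h_D$. It gives $q\le Q^{O(1)}$ with $\|q\alpha\|\le Q^{O(1)}X^{-j-1}$. By the pigeonhole principle a single $q$ works with probability at least $Q^{-O(1)}$, and we take $q_{j+1}=qq_j$.

For $j=D+1$ the product of the $h_i$ is empty, and the statement is the conclusion of the lemma.
\end{proof}

\end{document}
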